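# The boundary of a non-collapsed RCD space and the sharp size of its non-manifold set

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A *space* is a non-collapsed RCD$(K,N)$ space $(X,d,\mathfrak m=\mathcal H^N)$ with $N\ge2$. Two boundaries have been proposed. De Philippis and Gigli [DPG] set $\partial X=\overline{\mathcal S^{N-1}\setminus\mathcal S^{N-2}}$. Kapovitch and Mondino [KM] define $\partial_{KM}X$ inductively, as the set of points having a tangent cone $C(Z)$ with $\partial_{KM}Z\ne\emptyset$. Write
$$\Omega=X\setminus\partial X,\qquad \rho=d(\cdot,\partial X),\qquad \sigma=\mathcal H^{N-1}|_{\partial X}.$$

**Previous results.** The structure theorem [KM, Theorem 1.7] decomposes $X$ into a manifold, the set $\partial_{KM}X$ of dimension at most $N-1$, and a remainder of dimension at most $N-2$.

Bruè, Naber and Semola [BNS] proved that $\partial X$ is rectifiable and upper Ahlfors regular, and that $X$ is a manifold with boundary outside a closed set of dimension at most $N-2$. They obtained lower measure bounds and stability of boundary points for limits of smooth manifolds with convex boundary, and left the general case open. Pasqualetto, Peng and Violo [PPV] have recently given equivalent formulations of the open lower bound and of the related Laplacian comparison.

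For non-collapsed Ricci limits, the non-manifold set has locally finite $\mathcal H^{N-2}$-measure [CJN], and it is empty if $N=3$ [ST]. Its codimension was conjectured to be at least 3 for RCD spaces [KM, Conjecture 1.8]. For Ricci limits it was conjectured to be at least 4 (Anderson–Cheeger–Colding–Tian; see [KM, Remark 1.9], and [BPS] for partial results).

**New results.** We complete the boundary part of the structure theorem and show that its codimension is optimal.

**Theorem A.** *Let $X$ be any non-collapsed RCD$(K,N)$ space.*

1. *$\partial_{KM}X=\partial X$. Every tangent cone at a point of this closed set has boundary, and no tangent cone at any other point does.*
2. *If non-collapsed RCD$(K,N)$ spaces $X_i$ converge to $X$, then $\partial X_i\to\partial X$ in the Kuratowski sense.*
3. *If $x\in\partial X$ and $\mathfrak m(B_1(x))\ge a>0$, then $C^{-1}r^{N-1}\le\sigma(B_r(x))\le Cr^{N-1}$ for $0<r\le1$, with $C=C(K,N,a)$.*
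4. *If $\partial X\neq\emptyset$, then $\Delta\rho\le-K\rho$ weakly in $\Omega$.*
5. *Let $M$ be the set of points with a neighbourhood homeomorphic to an open subset of $\mathbb R^N_+$. Then $\dim_{\mathcal H}(X\setminus M)\le N-2$, and the manifold boundary of $M$ is exactly $M\cap\partial_{KM}X$.*

The upper bound in (3) and the dimension bound in (5) are from [BNS]. Theorem A answers Questions 4.4, 4.7, 4.8, 4.9 and 5.13 of [KM] and Open Question 7.3 of [BNS]. It does not assert that the double of $X$ is RCD.

**Theorem B.** *For every $N\ge4$ there is a compact non-collapsed limit $X$ of closed $N$-manifolds with $\mathrm{Ric}\ge0$ such that $\partial X=\emptyset$ and $\mathcal H^{N-2}(X\setminus M)>0$.*

Thus the codimension 3 and codimension 4 conjectures above are both false.

The main step towards Theorem A is a Bochner inequality up to the boundary for harmonic functions with *Dirichlet* boundary values. The RCD condition supplies it only for Neumann values, and we transfer it by a Rellich identity (§§3–4). Theorem A is deduced in §5. The proof of Theorem B (§6) is independent.

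## 2. Background

In §§2–4 we take $K\le0$. We use the following known facts.

**(R1)** [DPG]. Pointed spaces with a uniform lower volume bound are precompact, and volumes converge. The density $\vartheta(x)=\lim_{r\to0}\mathfrak m(B_r(x))/\omega_Nr^N$ is lower semicontinuous, also along converging spaces. It equals 1 exactly at regular points and is at most $1/2$ on $\partial X$. Balls of almost maximal volume are almost Euclidean, and $\dim_{\mathcal H}\mathcal S^k\le k$. If $K=0$ and $r^{-N}\mathfrak m(B_r(x))$ is constant, then $X$ is a cone with vertex $x$. By the splitting theorem, a cone has the form $\mathbb R^k\times C(Z)$ with vertex set exactly $\mathbb R^k\times\{o\}$.

Call $(x,r)$ *$\varepsilon$-flat* if $x\in\partial X$, $|K|r^2\le\varepsilon$, and $B_r(x)$ is $\varepsilon r$-close to $B_r(0)\subset\mathbb R^N_+$ in the pointed Gromov–Hausdorff sense.

**(R2)** [BNS, Theorems 1.2, 1.4, 1.8 and §8].

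- For $r\le1$ we have $\sigma(B_r(x))\le Cr^{N-1}$ and $\mathfrak m(B_1(x)\cap\{\rho<r\})\le Cr$, with $C$ depending on $K,N$ and a lower volume bound.
- $\operatorname{supp}\sigma=\partial X$, and the measures $\sigma$ converge weakly under non-collapsed convergence.
- For each $\varepsilon$ there is $\varepsilon'$ with the following property. If $(p,16r)$ is $\varepsilon'$-flat, $x\in\partial X\cap B_r(p)$ and $s<r$, then $(x,s)$ is $\varepsilon$-flat and $\sigma(B_s(x))\ge\frac12\omega_{N-1}s^{N-1}$.

**(R3)** We use the standard elliptic and heat kernel estimates [BB, J, JLZ], and cutoffs with $r|\nabla\psi|+r^2|\Delta\psi|\le C$ [MN]. Bounded harmonic functions on converging spaces subconverge locally uniformly and in $W^{1,2}_{loc}$, and harmonic functions on the limit arise locally in this way [AH]. A harmonic function $h$ satisfies [G, H]
$$\operatorname{tr}\operatorname{Hess}h=0,\qquad \tfrac12\Delta|\nabla h|^2\ge|\operatorname{Hess}h|^2+K|\nabla h|^2.$$
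Since $|\nabla|\nabla h||^2\le\frac{N-1}N|\operatorname{Hess}h|^2$, this gives
$$\Delta|\nabla h|\ge\frac{|\operatorname{Hess}h|^2}{N|\nabla h|}+K|\nabla h|.\tag{2.1}$$

Call $v$ *admissible* on an open set $U$ if it is continuous, nonnegative, harmonic on $U\cap\Omega$ and zero on $U\cap\partial X$. It is then subharmonic on $U$. Put $v^*(x,r)=\sup_{B_r(x)}v$.

Call $\partial X$ *thick* if $\sigma(B_r(x))\ge cr^{N-1}$ for $x\in\partial X$ and $r\le1$, with $c>0$ locally uniform in $x$. Together with (R2), thickness implies the capacity density condition [HK, Theorem 5.9]. Hence solutions of Dirichlet problems attain their boundary values, and admissible functions satisfy [BB, Chapter 11]
$$v^*(x,s)\le C(s/r)^\gamma v^*(x,r)\qquad(x\in\partial X,\ s\le r)\tag{2.2}$$
for some $\gamma>0$. These statements are local. So along a uniformly thick convergent sequence the boundaries converge, by (R2), and bounded admissible functions subconverge locally uniformly to admissible functions.

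**Lemma 2.1.** *Let $0\le q\in L^1_{loc}(U)$. Suppose $\int q(\Delta\phi-K\phi)\ge0$ for all $0\le\phi\in\mathrm{Lip}_c(U)$ with bounded Laplacian. Then $q\in L^\infty_{loc}\cap W^{1,2}_{loc}$, and so $\Delta q\ge Kq$ weakly.*

*Proof.* Take a cutoff $\psi$ in $U$ equal to 1 on $B_{2r}$, and a bounded $f\ge0$ supported in $B_r$. Test with $\psi P_tf$, where $P_t$ is the heat flow. Gaussian bounds give $\frac d{dt}\big(e^{-Kt}\int q\psi P_tf\big)\ge-C\|f\|_1$ for $0<t\le1$. Integrating yields $\int qf\le C\|f\|_1$, so $q$ is locally bounded.

Next, $\Delta q$ is a Radon measure, and $h=\psi q$ satisfies $\Delta h=\psi\Delta q+2\operatorname{div}(q\nabla\psi)-q\Delta\psi$. Pairing with $P_{2t}h$ gives $\|\nabla P_th\|_2^2\le C+C\|\nabla P_th\|_2$. Hence $h\in W^{1,2}$. ∎

## 3. The Bochner inequality at a flat boundary point

**Proposition 3.1.** *There is $\varepsilon_0(N)>0$ with the following property. Suppose $(p,r)$ is $\varepsilon_0$-flat for some $r$, and $v$ is admissible near $p$. Then on a neighbourhood of $p$ the function $q=|\nabla v|$ lies in $W^{1,4/3}$, and*
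$$\int(\nabla\phi\cdot\nabla q+K\phi q)\le0\qquad\text{for all }0\le\phi\in\mathrm{Lip}_c.\tag{3.1}$$

The test function need not vanish on $\partial X$.

We choose constants $\varepsilon_0\ll\varepsilon\ll\delta\ll1$ depending only on $N$. In this section $c,C$ depend only on $N$, and not on $\delta$. By (R2), after rescaling we may assume that $v$ is admissible on $B_{1/\varepsilon}(p)$, and that the boundary there is $\varepsilon$-flat and uniformly thick at all scales up to $1/\varepsilon$.

### Step 1. Coordinates at all scales

Let $x\in\partial X\cap B_3(p)$ and $r\le1$. By flatness, Harnack chains give $v\le C_R(r/\rho)^Cv^*(x,r)$ on $B_{2Rr}(x)$, for fixed $R$ and small $\varepsilon$. By the tube estimate in (R2), a small power of $r/\rho$ has bounded mean. The sup estimate for subharmonic functions therefore gives $v^*(x,Rr)\le C_Rv^*(x,r)$.

We may assume $v\not\equiv0$ near $p$ and normalize $v^*(p,1)=1$. Admissible functions on $\mathbb R^N_+$ are multiples of $x_N$, so compactness gives
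$$\big|v/v^*(x,r)-\rho/r\big|\le\Psi(\varepsilon)\quad\text{on }B_{1000r}(x),\tag{3.2}$$
where $\Psi(\varepsilon)\to0$ as $\varepsilon\to0$. In particular, halving $r$ changes $v^*(x,r)/r$ by a factor between $2^{-\delta}$ and $2^\delta$.

We also need a version of the Cheeger–Naber transformation theorem (cf. [CJN]). For $h$ harmonic on $B_r$, let $E(s)$ be the mean of $|\nabla h|^2$ on $B_s$. If $B_r$ is close enough to a Euclidean ball or half-ball and $|K|r^2$ is small, then
$$E(r)\le2^\delta E(r/2)\ \Longrightarrow\ 2^{-\delta}E(r/4)\le E(r/2)\le2^\delta E(r/4).\tag{3.3}$$
Indeed, in the model (after even reflection) $E(s)=\sum a_js^{2j}$ with $a_j\ge0$. This function is nondecreasing. Its logarithm is strictly convex in $\log s$ unless there is a single term, which the hypothesis forces to be $a_0$. So the conclusion holds strictly in the model when $E(r/2)=1$, and (3.3) follows by compactness.

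Choose $u=(u_1,\dots,u_{N-1})$ harmonic on all of $B_{10}(p)$ and approximating $(x_1,\dots,x_{N-1})$. Put $G_{ab}=\nabla u_a\cdot\nabla u_b$, and let $G(B)$ be the mean of $G$ on $B$. Iterating (3.3) for all linear combinations of the $u_a$ gives
$$C^{-1}(s/r)^\delta G(B_r(x))\le G(B_s(x))\le C(r/s)^\delta G(B_r(x))\qquad(s\le r).\tag{3.4}$$

### Step 2. Covering a layer

For small $t>0$ choose $r(x)$ with $v^*(x,r(x))=t$. By (3.2), $t^{1+2\delta}\le r(x)\le t^{1-2\delta}$, and $r$ varies by at most one percent on $\partial X\cap B_{100r(x)}(x)$.

Take a maximal disjoint family $B_{r_i/10}(x_i)$ with $x_i\in\partial X\cap B_2(p)$ and $r_i=r(x_i)$. Set
$$B_i=B_{4r_i}(x_i),\quad L_i=4B_i\cap\{t<v<2t\},\quad U_i=10B_i\cap\{t/2<v<4t\}.$$
The balls $10B_i$ have bounded overlap, and the balls $B_{3r_i}(x_i)$ cover $\{v\le2t\}\cap B_1(p)$. Choose a partition of unity $\zeta_i$ on this last set, with $\operatorname{supp}\zeta_i\subset B_i$ and $|\nabla\zeta_i|\le C/r_i$.

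Working *in the units of $B_i$* means dividing distances by $r_i$, replacing $v$ by $v/t$, and replacing $u$ by $r_i^{-1}G(B_{r_i}(x_i))^{-1/2}(u-u(x_i))$. By (3.2), (3.4) and Liouville's theorem, $(u,v)$ is then close on $20B_i$ to orthonormal coordinates of $\mathbb R^N_+$. So in these units:

- $|\nabla u|\le C$ on $10B_i$, and $q\le C$ on $U_i$;
- $\|\operatorname{Hess}u\|_{L^2(10B_i)}+\|\operatorname{Hess}v\|_{L^2(U_i)}\le C$;
- the Gram matrix $\Gamma$ of $(\nabla u,\nabla v)$ is close to the identity in $L^1(U_i)$.

Chaining the Sobolev–Poincaré inequality along boundedly many small balls in $U_i$ gives, for some $m_0(N)>2$,
$$\|f-\bar f\|_{L^{m_0}(L_i)}\le C\|\nabla f\|_{L^2(U_i)}.\tag{3.5}$$
Here $\bar f$ is the mean over any subset of $L_i$ of measure at least $c$.

For any prescribed $m_1(N)<\infty$, and $\delta$ small, we also have
$$\|\Gamma^{-1}\|_{L^{m_1}(L_i)}\le C.\tag{3.6}$$
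To see this, let $y\in L_i$. All balls $B_s(y)$ with $s\le1/10$ are almost Euclidean, so (3.3) gives $\Gamma(B_s(y))\ge cs^\delta$. Suppose $y$ is a Lebesgue point at which the maximal function of $1_{U_i}|\nabla\Gamma|^2$ is at most $\Lambda$, where $\Lambda\ge1$. Telescoping the Poincaré inequality gives $|\Gamma(y)-\Gamma(B_s(y))|\le Cs\sqrt\Lambda$. Taking $s$ to be a small multiple of $1/\Lambda$ yields $\Gamma(y)\ge c\Lambda^{-\delta}$. The remaining points have measure at most $C/\Lambda$, which proves (3.6). The same bound follows for $G^{-1}$.

### Step 3. A Rellich identity

Put $u_N=v$, and denote inverse matrices by upper indices. On the part of $\Omega\cap B_1(p)$ where $v$ is small, define
$$e=(\Gamma^{NN})^{-1/2}\sum_{j=1}^N\Gamma^{Nj}\nabla u_j,\qquad n=\nabla v/q,\qquad\alpha=|e-n|.$$
The field $e$ has unit length and is orthogonal to $\nabla u_1,\dots,\nabla u_{N-1}$. By (3.6) its coefficients lie in $W^{1,3/2}_{loc}$, as one sees by replacing $\Gamma$ with $\Gamma+s\,\mathrm{Id}$ and letting $s\downarrow0$. So the Leibniz rules apply, and $\operatorname{div}e=\operatorname{tr}\nabla e$ by (R3).

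With $a,b$ summed from 1 to $N-1$, put
$$J=\tfrac12G^{ab}\nabla G_{ab},\qquad H^2=G^{ab}\langle\operatorname{Hess}u_a,\operatorname{Hess}u_b\rangle.$$
Differentiating $e\cdot\nabla u_a=0$ and $|e|=1$ gives $|\nabla e|\le CH$ and $\operatorname{div}e=-J\cdot e$. Also $|J|\le CH$. Define
$$Z=q\nabla v-2(e\cdot\nabla v)\nabla v+q^2e.$$
Then $|Z|=q^2\alpha$ and $Z\cdot\nabla v=\frac12q^3\alpha^2$. Since $\Delta v=0$ and $\nabla_ne\perp e$,
$$\begin{aligned}\operatorname{div}Z&=\nabla q\cdot\nabla v+q^2(\operatorname{div}e-2\nabla_ne\cdot n)\\&=\nabla q\cdot\nabla v-qJ\cdot\nabla v+O(q^2H\alpha).\end{aligned}\tag{3.7}$$

Fix $\phi=\psi^2$ with $0\le\psi\in\mathrm{Lip}_c(B_1(p))$. Constants $C_\phi$ and terms $o(1)$, as $t\to0$, may depend on $\psi$. Fix $0\le\kappa\in C_c^\infty(1,2)$ with $\int\kappa=1$, and write
$$[f]_t=\frac1t\int\kappa(v/t)f\,d\mathfrak m,\qquad\chi_t=\int_{v/t}^\infty\kappa(s)\,ds.$$
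Define
$$F(t)=[\phi\nabla q\cdot\nabla v]_t,\qquad I(t)=[\phi qJ\cdot\nabla v]_t,\qquad\mathcal E(t)=\int_{\{v>t\}}\phi\,\frac{|\operatorname{Hess}v|^2}q,$$
$$W(t)=[(t/v)\phi q^3]_t,\qquad\tau(t)=\tfrac12[(t/v)\phi q^3\alpha^2]_t\ge0.$$

Testing (2.1) with $\phi(1-\chi_t)$ gives
$$F(t)+\int(1-\chi_t)\Big(\nabla\phi\cdot\nabla q+K\phi q+\phi\frac{|\operatorname{Hess}v|^2}{Nq}\Big)\le0.\tag{3.8}$$
By Young's inequality,
$$F(t)\le C_\phi-\tfrac1{2N}\mathcal E(2t).\tag{3.9}$$
We will show that $\mathcal E(0)<\infty$ and $\limsup_{t\to0}F(t)\ge0$.

Integration by parts gives $\frac d{dt}[(t/v)\phi V\cdot\nabla v]_t=[\operatorname{div}(\phi V)]_t$. Taking $V=q\nabla v$ and $V=Z$, we get
$$\begin{aligned}W'&=F+[q\nabla\phi\cdot\nabla v]_t,\\ \tau'&=F-I+[\nabla\phi\cdot Z]_t+O([\phi q^2H\alpha]_t).\end{aligned}\tag{3.10}$$

A contribution to $F$, $I$, $\mathcal E$, $W/t$ or $\tau/t$ computed in the units of $B_i$ must be multiplied by $w_i=tr_i^{N-3}$. For $\phi_i=\sup_{B_i}\phi$ we have
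$$\phi_i\le2\inf_{10B_i}\phi+C_\phi r_i^2,\qquad\sum_iw_ir_i^2=o(1).\tag{3.11}$$

### Step 4. A rough estimate

In the original units, $\mathfrak m(\{v<4t\}\cap B_1(p))\le Ct^{1-C\delta}$. On the layer $\{t<v<2t\}\cap B_1(p)$ we have $q\le Ct^{-C\delta}$, and $\int|G^{-1}|\le Ct^{1-C\delta}$ by (3.4) and (3.6). As $\operatorname{Hess}u\in L^2$, Cauchy–Schwarz gives $[\phi q^2H]_t\le C_\phi t^{-1/2-C\delta}$. Hence
$$|W'-F|+|\tau'-F|\le C_\phi t^{-2/3}.\tag{3.12}$$

We claim that $\tau\le C\lambda W+o(1)$ for every $\lambda>0$. Call $i$ *good* if $\int_{B_R(x_i)}|\operatorname{Hess}u|^2\le1/R$ in the units of $B_i$. For $R=R(\lambda)$ large and $t$ small, good indices satisfy $\int_{L_i}q^3\alpha^2\le\lambda$ in these units.

Otherwise, take a limit with $R\to\infty$ and $t\to0$. The limit is RCD$(0,N)$ and carries $N-1$ harmonic functions with orthonormal gradients. They split off $\mathbb R^{N-1}$, by the functional splitting theorem [ABS]. Being flat at all scales, the limit is $\mathbb R^N_+$, and $v\to x_N$. So $\Gamma\to\mathrm{Id}$ and $\alpha\to0$ in measure on $L_i$, a contradiction.

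By (3.11), the good balls contribute at most $C\lambda W+o(1)$ to $\tau$. On the other balls the maximal function of $1_{B_5(p)}|\operatorname{Hess}u|^2$ is at least $c_Rt^{-2+C\delta}$. Their union therefore has measure at most $C_Rt^{2-C\delta}$, and contributes $o(1)$. This proves the claim.

By (3.12), $W-\tau$ is bounded. The claim then shows that $W$ is bounded and that $\tau(t)\to0$. Integrating (3.12) and using (3.9), we obtain
$$\tau(t)+\frac1{2N}\int_0^t\mathcal E(2s)\,ds\le C_\phi t^{1/3}.\tag{3.13}$$

### Step 5. Using the Bochner inequality for $u$

In the units of $B_i$, define the uniformly bounded numbers
$$a_i=\|\operatorname{Hess}u\|_{L^2(U_i)},\quad b_i=\|\operatorname{Hess}v\|_{L^2(U_i)},\quad\ell_i=\|\operatorname{Hess}u\|_{L^1(B_i\cap\{v<2\})}.$$
In the original units, let $q_i,G_i$ be the means of $q,G$ on $B_i\cap\{t<v<2t\}$, and put $A=\sum\zeta_iq_iG_i^{-1}$.

If $B_j$ meets $B_i$, then $B_j\subset4B_i$. So (3.5), (3.6) and Hölder's inequality give the following in the units of $B_i$, on the part of $B_i\cap\{v<2\}$ lying in $\operatorname{supp}\phi$:
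$$c\le A\le C,\qquad|\nabla A|\le C(a_i+b_i),\qquad\|qG^{-1}-A\|_{L^2(\{1<v<2\})}\le C(a_i+b_i).\tag{3.14}$$
Similarly, $\|G^{-1}-G_i^{-1}\|_{L^2(L_i)}\le Ca_i$.

Since $H\le C(1+|G^{-1}-G_i^{-1}|)|\operatorname{Hess}u|$, Young's inequality bounds the last term of (3.10) by $\tau/(8t)+C\sum w_i\phi_ia_i^2$. Also
$$|[\nabla\phi\cdot Z]_t|\le\tau/(8t)+Ct[|\nabla\psi|^2q]_t=\tau/(8t)+o(1).$$

Next, $I=-\frac12\int\phi qG^{ab}\nabla G_{ab}\cdot\nabla\chi_t$. Replacing $qG^{-1}$ by $A$ costs at most $C\sum w_i\phi_i(a_i+b_i)a_i$.

The functions $u_a$ are harmonic on an open subset of $X$ that includes the boundary. Diagonalize each constant matrix $q_iG_i^{-1}$, apply the Bochner inequality with test function $\phi\chi_t\zeta_i$, and sum. This gives
$$-\tfrac12\int\nabla(\phi\chi_tA^{ab})\cdot\nabla G_{ab}\ge\int\phi\chi_tA^{ab}\big(\langle\operatorname{Hess}u_a,\operatorname{Hess}u_b\rangle+KG_{ab}\big).$$
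As $|A|\le Ct^{-C\delta}$, the terms containing $K$ or $\nabla\phi$ are $O(t^{1/2-C\delta})$. The term containing $\nabla A$ is at most $C\sum w_i\phi_i(a_i+b_i)\ell_i$. Altogether,
$$\begin{aligned}\tau'-\frac\tau{4t}\le F&-\int\phi\chi_tA^{ab}\langle\operatorname{Hess}u_a,\operatorname{Hess}u_b\rangle\\&+C\sum w_i\phi_i(a_i+b_i)(a_i+\ell_i)+o(1).\end{aligned}\tag{3.15}$$

We now express the right side through a measure independent of $t$. Put
$$\bar A(y)=\frac{v(y)}{\rho(y)}G(B_{2\rho(y)}(y))^{-1},\qquad d\mu=\phi\,\bar A^{ab}\langle\operatorname{Hess}u_a,\operatorname{Hess}u_b\rangle\,d\mathfrak m.$$
By Step 1, in the units of $B_i$ we have $cv^{3\delta}\le\bar A\le Cv^{-3\delta}$ on $10B_i\cap\{0<v<4\}$. The same comparison at scale one shows that
$$\nu(T):=\int_{\{v<T\}}v^{3\delta}\,d\mu<\infty\qquad\text{for small }T.$$
In the units of $B_i$, the bound $v\ge c\rho^{1+\delta}$ and the tube estimate give $\int_{B_i}v^{-1/2}\le C$. By Cauchy–Schwarz,
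$$a_i^2+\ell_i^2\le C\int_{10B_i\cap\{v<4\}}v^{1/2}|\operatorname{Hess}u|^2.$$
Finally, put $D(t)=\mathcal E(t/2)-\mathcal E(4t)$. By (3.11), $\sum w_i\phi_ib_i^2\le CD+o(1)$. Applying Young's inequality and (3.11) to (3.15) gives
$$\tau'-\frac\tau{4t}\le F+\frac D{16N}-c\int_{\{v<t\}}\Big(\frac vt\Big)^{3\delta}d\mu+C\int_{\{v<4t\}}\Big(\frac vt\Big)^{1/4}d\mu+o(1).\tag{3.16}$$

### Step 6. Absorbing the error

Let $\mathcal A_Tf=\frac34T^{-3/4}\int_0^Tt^{-1/4}f(t)\,dt$, which is an average over $(0,T)$. By (3.13), the average of the left side of (3.16) equals $3\tau(T)/(4T)\ge0$.

For $\theta\le1/2$, the average of the first integral in (3.16) is at least $cT^{-3\delta}\nu(\theta T)$. The average of the second is at most
$$C\int_{\{v<4T\}}(v/T)^{1/4}d\mu\le CT^{-3\delta}\big(\theta^{1/8}\nu(\theta T)+\nu(4T)-\nu(\theta T)\big).$$
Fixing $\theta=\theta(N)$ small, we get
$$\mathcal A_T\Big(F+\frac D{16N}\Big)\ge T^{-3\delta}\Big\{c\,\nu(\theta T)-C\big(\nu(4T)-\nu(\theta T)\big)\Big\}-o(1).$$

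The right side has nonnegative upper limit as $T\to0$, by Widman's hole-filling argument. Indeed, if the braces are negative for all small $T$, then $\nu(\theta T)\le\frac C{C+c}\nu(4T)$. Hence $\nu(T)=O(T^\beta)$ with $\beta=\beta(N)>0$. We choose $\delta$ with $3\delta<\beta$, and then the right side tends to zero.

So $\mathcal A_T(F+D/16N)\ge-o(1)$ along some sequence $T\to0$. A change of variables gives $\mathcal A_TD\le4\mathcal A_T\mathcal E(2\,\cdot)$, and this is finite by (3.13). Now (3.9) shows that $\mathcal A_T\mathcal E(2\,\cdot)$ is bounded along the sequence. Therefore $\mathcal E(0)<\infty$.

It follows that $D(t)\to0$, and hence $\limsup_{t\to0}F(t)\ge0$. By (3.8), inequality (3.1) holds for $\phi=\psi^2$, with the integral taken over $\Omega$.

It remains to show that $q$ is Sobolev across the null set $\partial X$. Taking $\phi=1$ on $B_{1/2}(p)$ shows that $f=\sqrt q$ has finite energy on $\Omega\cap B_{1/2}(p)$. Let $f_i$ be its mean on $B_i\cap\{t<v<2t\}$. By (3.5), the functions $(1-\chi_t)f+\chi_t\sum\zeta_if_i$ are bounded in $W^{1,2}(B_{1/4}(p))$, and they converge to $f$ as $t\to0$. Thus $f\in W^{1,2}\cap L^4$ and $q\in W^{1,4/3}$ on $B_{1/4}(p)$.

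A general test function $\phi$ is approximated by $(\sqrt{\phi+s}-\sqrt s)^2$. This proves Proposition 3.1. ∎

## 4. Removing the non-flat boundary points

**Proposition 4.1.** *If $\partial X$ is thick and $v$ is admissible on $U$, then $q=|\nabla v|\in L^\infty_{loc}(U)\cap W^{1,2}_{loc}(U)$ and $\Delta q\ge Kq$ on $U$.*

*Proof.* Let $S$ be the set of points of $U$ having no neighbourhood on which the conclusion of Proposition 3.1 holds. It is relatively closed, and consists of boundary points that are not $\varepsilon_0$-flat at any scale. Fix a compact $Q\subset S$, and put $h(x,r)=r^{N-3}v^*(x,4r)$.

We claim that $Q$ has finite covers by balls $B_{r_j}(x_j)$, with $x_j\in Q$, for which $\max r_j$ and $\sum h(x_j,r_j)$ are arbitrarily small.

For $\eta>0$, let $Q_m$ consist of the points of $Q$ whose Bishop–Gromov ratio varies by at most $\eta$ on $(0,1/m]$. Then $Q=\bigcup_m Q_m$. It suffices to find $\theta,\eta\in(0,1)$ such that
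$$\sum_lh(y_l,\theta r)\le\tfrac12h(x,r)\tag{4.1}$$
whenever $x\in Q_m$, $r\le\eta/m$, and $\{y_l\}$ is a maximal $\theta r$-separated subset of $Q_m\cap B_r(x)$. Indeed, iterating (4.1) covers each $Q_m$ with arbitrarily small sum, and $Q$ is compact.

Fix a small $\theta$, and suppose (4.1) fails along a sequence with $\eta\to0$. Rescale so that $r=1$ and $v^*(x,4)=1$. The limit space is a cone $\mathbb R^k\times C(Z)$ with boundary. All limits of points of $Q_m$ lie in its vertex set $\mathbb R^k\times\{o\}$. So eventually there are at most $C\theta^{-k}$ points $y_l$.

If $k\le N-3$, then (2.2) bounds the sum by $C\theta^{\gamma}$.

If $k\ge N-2$, the cone is the product of $\mathbb R^{N-2}$ with a planar sector of angle at most $\pi$. Non-flatness forces the angle to be at most $\pi-c(N)$, so $k=N-2$. Comparison with a slightly wider wedge bounds the limit of $v$ on $B_2$ by $C\operatorname{dist}(\cdot,\mathbb R^{N-2})^{1+c'}$, with $c'(N)>0$. By uniform convergence, the sum is eventually at most $C\theta^{c'}$.

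The constants do not depend on $\theta$, so both cases are contradictory for small $\theta$. The claim follows.

Now let $0\le\phi\in\mathrm{Lip}_c(U)$ have bounded Laplacian, and apply the claim to $Q=S\cap\operatorname{supp}\phi$. Choose cutoffs $\psi_j$ equal to 0 on $B_{r_j}(x_j)$ and to 1 outside $B_{2r_j}(x_j)$. Put $\psi=\min_j\psi_j$. By Kato's inequality, each of $\Delta\psi$, $|\nabla\psi|$ and $1-\psi$ is bounded above by
$$g=C\sum_jr_j^{-2}1_{B_{2r_j}(x_j)}.$$
By Caccioppoli's inequality, $\int gq\le C\sum h(x_j,r_j)$, which is arbitrarily small.

Apply (3.1) on $U\setminus S$ to $\phi\psi$, and integrate by parts:
$$K\int\phi\psi q\le\int q(\psi\Delta\phi+2\nabla\phi\cdot\nabla\psi)-\int\nabla(\phi q)\cdot\nabla\psi\le\int q\psi\Delta\phi+C_\phi\int gq.$$
Thus $\int q(\Delta\phi-K\phi)\ge0$, and Lemma 2.1 applies. ∎

## 5. Proof of Theorem A

We first show that thickness with any constant improves to thickness with a uniform one.

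**Lemma 5.1.** *For $a>0$ there is $c_1(a,N)>0$ with the following property. Suppose $K=0$, $\partial X$ is thick, $x\in\partial X$, and $\mathfrak m(B_r(x))\ge a\omega_Nr^N$ for all $r$. Then $\sigma(B_r(x))\ge c_1r^{N-1}$ for all $r$.*

*Proof.* Otherwise, after scaling, there are such spaces $(X_i,x_i)\to(X,x)$ with $\sigma(B_1(x_i))\to0$. By (R2), $B_1(x)\cap\partial X=\emptyset$. Let $E$ be a subsequential Kuratowski limit of $\partial X_i$. Its points have density at most $1/2$, so $E\cap B_1(x)\subset\mathcal S^{N-2}$.

Choose a ball with $\bar B_{2s}(y)\subset B_1(x)\setminus E$, and points $y_i\to y$. Solve
$$-\Delta v_i=1_{B_s(y_i)},\qquad v_i\in W_0^{1,2}(B_2(x_i)\setminus\partial X_i).$$
The $v_i$ are nonnegative and uniformly bounded in $L^\infty\cap W^{1,2}$. They are admissible on $B_2(x_i)\setminus\bar B_s(y_i)$.

They are also locally uniformly Lipschitz on $B_1(x_i)$. Near $\bar B_s(y_i)$ this is the interior gradient estimate. Elsewhere it follows from Proposition 4.1 and the mean value inequality, whose constant does not involve thickness.

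A limit $v\ge0$ is therefore locally Lipschitz, has $v(x)=0$, and solves $-\Delta v=1_{B_s(y)}$ on $B_1(x)\setminus E$. Since $\mathcal H^{N-1}(E\cap B_1(x))=0$, the set $E$ can be cut off by functions with gradients small in $L^1$. So the equation holds on all of $B_1(x)$. This contradicts the strong minimum principle. ∎

**Proof of (2).** By (R2), every point of $\partial X$ is a limit of points of $\partial X_i$.

For the converse, call a point $y$ of an $N$-dimensional space $Y$ *exceptional* if $y\notin\partial Y$ but $(Y,y)$ is a non-collapsed limit of spaces, with a common lower Ricci bound, pointed at boundary points. Suppose exceptional points exist, and let $\Theta\in(0,1/2]$ be the supremum of their densities.

Tangent cones at exceptional points have no boundary, by (R2), and neither do limits of these cones. A diagonal argument therefore gives RCD$(K_i,N)$ spaces with $K_i\to0$ and
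$$(X_i,x_i)\to(C,o),\qquad x_i\in\mathcal S^{N-1}\setminus\mathcal S^{N-2},$$
where $C$ is a cone without boundary whose vertex $o$ has density $\Theta$.

Fix $0<c_0<\min\{c_1(\Theta,N),\omega_{N-1}/2\}$, and put
$$r_i=\sup\{r\le1:\sigma(B_r(x_i))\ge c_0r^{N-1}\}.$$
By (R2), $r_i>0$ and $r_i\to0$. A limit $(Y,y)$ of $(X_i,d_i/r_i,x_i)$ is RCD$(0,N)$ and has asymptotic volume ratio at least $\Theta$. It satisfies
$$\sigma(\bar B_1(y))\ge c_0,\qquad\sigma(B_R(y))\le c_0R^{N-1}\quad(R>1).\tag{5.1}$$

We show that $\partial Y$ is thick. First consider the open set $\{\vartheta>\Theta\}$. Suppose $z_j\in\partial Y$ converge to a point $z$ of this set, and $s_j^{1-N}\sigma(B_{s_j}(z_j))\to0$ with $s_j\le1$. Since $z\in\operatorname{supp}\sigma$, we have $s_j\to0$. The base point of a limit of $(Y,d/s_j,z_j)$ is then exceptional. By Bishop–Gromov its density is at least $\vartheta(z)>\Theta$, which is impossible. So thickness holds locally on $\{\vartheta>\Theta\}$.

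If this set is not all of $Y$, then $Y$ is a cone, and $\{\vartheta=\Theta\}$ is its vertex set $V=\mathbb R^k\times\{o\}$. Translations and dilations act cocompactly on $Y\setminus V$. So $\sigma(B_r(z))\ge cr^{N-1}$ for $z\in\partial Y$ and $r\le2d(z,V)$. For larger $r$, the ball $B_r(z)$ contains a ball of radius $r/2$ about a vertex. That ball has boundary measure $c'r^{N-1}$, and $c'>0$ by (5.1).

Thus $\partial Y$ is thick and nonempty. Lemma 5.1 now contradicts (5.1) as $R\to\infty$, because $c_0<c_1$. So there are no exceptional points. ∎

**Proof of (3).** If the lower bound failed, rescaling and (R2) would produce an exceptional point. ∎

In particular every boundary is thick, and Proposition 4.1 holds for every space.

**Proof of (1).** By (2), a tangent cone $C(Z)$ at $x$ has boundary if and only if $x\in\partial X$. The tangent cones of $C(Z)$ away from its vertex are the products of $\mathbb R$ with tangent cones of $Z$. Hence $\partial C(Z)\ne\emptyset$ if and only if $\partial Z\ne\emptyset$. The two definitions agree in dimension one, so induction gives $\partial_{KM}X=\partial X$. ∎

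**Proof of (5).** By [KM, Theorem 5.1], no interior point of the manifold $M$ lies in $\partial_{KM}X$. Conversely, manifold boundary points are singular, by [KM, Theorem 4.11]. Those lying in $\Omega$ thus form an $(N-1)$-manifold contained in $\mathcal S^{N-2}$. Hausdorff dimension dominates topological dimension, so this manifold is empty. ∎

**Proof of (4).** Here $K$ is arbitrary. Let $f\ge0$ be 1-Lipschitz with compact support in $\Omega$. For large $\lambda$ solve
$$\Delta v=\lambda^2(v-f)\ \text{ in }\Omega,\qquad v\in W_0^{1,2}(\Omega),$$
and put $w=|\nabla v|^2$.

The function $v(x)\cos\lambda s$ is admissible near $\partial X\times\{0\}$ in the space $X\times\mathbb R$. By Proposition 4.1, its squared gradient
$$w\cos^2\lambda s+\lambda^2v^2\sin^2\lambda s$$
is locally in $L^\infty\cap W^{1,2}$, with Laplacian locally bounded below. Average in $s$ against a bump function, and use $\Delta v^2=2w+2\lambda^2v^2$ near $\partial X$. This shows that $w$ has the same properties on $X$ near $\partial X$.

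In particular, the measure $\Delta w$ is nonnegative on the null set $\partial X$. Together with the Bochner inequality in $\Omega$, this gives on all of $X$
$$\Delta w\ge2Kw+2\lambda^2(w-\nabla v\cdot\nabla f)\ge(\lambda^2+2K)(w-a),\qquad a=\frac{\lambda^2}{\lambda^2+2K}.$$
So $h=(w-a)^+\in L^1$ satisfies $\Delta h\ge(\lambda^2+2K)h$. Testing with exhausting cutoffs of uniformly bounded Laplacian gives $h=0$. Thus $v$ is $\sqrt a$-Lipschitz, and $v\le\sqrt a\,\rho$.

By approximation, this also holds for $f=\min\{\rho,(R-d(x_0,\cdot))^+\}$. Given $0\le\phi\in\mathrm{Lip}_c(\Omega)$, take $R$ so large that $f=\rho$ near $\operatorname{supp}\phi$. Then
$$-\int\nabla\phi\cdot\nabla\rho=\lim_{\lambda\to\infty}\lambda^2\int\phi(v-f)\le\lim_{\lambda\to\infty}\lambda^2(\sqrt a-1)\int\phi\rho=-K\int\phi\rho.\qquad∎$$

## 6. Proof of Theorem B

We create infinitely many sharp vertices along the ridge of a convex hypersurface, and replace each vertex by a punctured $\mathbb{CP}^2$.

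The caps combine Perelman's core [P] with the slowly varying cones of Colding and Naber [CN]. Menguy [M] used such cores to produce infinite local topology. The use of convex hypersurfaces follows Li and Naber [LN]. A related recent construction of large sets with non-unique tangent cones is [HHL].

We use two results of [P].

- The complement of a ball in $\mathbb{CP}^2$ has a metric with $\mathrm{Ric}>0$ whose boundary is a strictly convex unit round sphere. Fix $\lambda_0\in(0,1)$ such that its principal curvatures are at least $2\lambda_0$.
- Suppose two manifolds with $\mathrm{Ric}>0$ are glued along isometric compact boundaries, and the sum of the second fundamental forms is positive definite. Then the metric can be smoothed near the seam, keeping $\mathrm{Ric}>0$.

Call a convex cone in $\mathbb R^5$ *sharp* if it is the cone over a smooth, positively curved convex body in an affine hyperplane, and the link of its boundary has volume less than $2\pi^2\lambda_0^3$. By Crofton's formula, link volume is monotone under inclusion of convex cones, and continuous under decreasing limits with nonempty interior.

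**Lemma 6.1.** *If $C$ is sharp, then $\mathbb{CP}^2\setminus\{pt\}$ has a complete metric with $\mathrm{Ric}\ge0$ that is isometric to $\partial C$ outside compact sets.*

*Proof.* Let $C$ be the cone over $D$. Take a ball $D_0\supset D$ in the same hyperplane, centred at the point nearest the vertex. The links of the cones over $(1-s)D_0+sD$ form a smooth family of positively curved convex hypersurfaces in $S^4$. They have sectional curvature greater than 1, and volume at least that of the last one.

Scale them down to that volume and apply Moser's theorem. We obtain metrics $g_s$ on $S^3$ with a common volume form. Here $g_1$ is the link of $\partial C$, the metric $g_0$ is round of radius $\lambda<\lambda_0$, and $\mathrm{Ric}_{g_s}\ge2b^3g_s$ for some $b\in(1,2)$. Make the path constant near its ends.

For large $L$ put $a=L^{-3/2}$. On $e^{-L}\le r\le1$ consider
$$dr^2+h(r)^2g_{s(r)},\qquad h=\frac{b\,r^{1-a}}{1-a},\qquad s=1+\frac{\log r}L.$$
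Both $h'$ and $h/r$ tend uniformly to $b$ as $L\to\infty$.

The slices have shape operator $(h'/h)\mathrm{Id}+B$, where $B$ is trace-free because the volume form is fixed. Moreover $|B|=O(L^{-1}r^{-1})$, and the first derivatives of $B$ are $O(L^{-1}r^{-2})$. For unit vectors $\xi$ tangent to a slice, the Riccati, Codazzi and Gauss equations give
$$r^2\mathrm{Ric}(\partial_r,\partial_r)=3a(1-a)-O(L^{-2}),\qquad r^2\mathrm{Ric}(\partial_r,\xi)=O(L^{-1}),$$
$$r^2\mathrm{Ric}(\xi,\xi)\ge2b-2-o(1).$$
Since $a\gg L^{-2}$, we have $\mathrm{Ric}>0$ for large $L$.

For $r\ge1$ keep $g_1$, and extend $h$ concavely with slope eventually equal to 1. This preserves $\mathrm{Ric}\ge0$, and the end is exactly the cone over $g_1$.

The inner boundary is round. After scaling its radius to 1, its principal curvatures have absolute value $\lambda h'<2\lambda_0$. So Perelman's core can be glued in. ∎

**The vertices.** Consider the convex body
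$$\mathcal K=\{(x,y)\in\mathbb R^3\times\mathbb R^2:\ |x|^2+|y|^2+\Lambda|y|\le1\}.$$
At a point of the ridge $S^2\times\{0\}$, the boundary of the tangent cone is the product of $\mathbb R^2$ with a two-dimensional cone of angle $2\pi\beta$, where $\beta=2/\sqrt{4+\Lambda^2}$. Its link has volume $2\pi^2\beta$. Choose $\Lambda$ so that $\beta<\lambda_0^3$.

Let $E$ be a closed nowhere dense subset of the ridge with $\mathcal H^2(E)>0$. Choose distinct ridge points $p_j\notin E$ whose accumulation set is $E$. Choose disjoint open balls $B_j\subset\mathbb R^5$ centred at $p_j$, with radii summing to less than $1/2$.

Every $z\in\mathcal K\setminus\{p_j\}$ satisfies $(z-p_j)\cdot p_j<0$. Hence the convex cone with vertex $p_j$ generated by $\mathcal K\setminus B_j$ has a compact cross-section. It lies in the tangent cone at $p_j$, so a slight enlargement of it is sharp and contains $\mathcal K\setminus B_j$ in its interior. Translating slightly, we obtain a sharp cone $C_j$ with
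$$\mathcal K\setminus B_j\subset\operatorname{int}C_j,\qquad\text{vertex }o_j\in B_j\cap\operatorname{int}\mathcal K.$$
Fix $s_j>0$ such that $\bar B_{3s_j}(o_j)\subset B_j\cap\operatorname{int}\mathcal K$, and put $V_j=\partial C_j\cap\bar B_{3s_j}(o_j)$.

**The manifolds.** Let $f_0$ and $f_j$ be the Minkowski functionals of $\mathcal K$ and $C_j$ about the origin. On $V_j$ we have $f_j=1$ and $f_l<1$ for all $l\ne j$. For $j\ge1$, the function $f_j$ is smooth wherever it is positive, except on the ray through $o_j$.

Mollify $f_0$, and take a regularized maximum of it with $f_1,\dots,f_k$. For small smoothing parameters, the level set at 1 is a convex hypersurface $S_k$ that contains $V_1,\dots,V_k$ and is smooth except at $o_1,\dots,o_k$. These hypersurfaces enclose a fixed ball and lie in $B_2(0)$. So their diameters are bounded above and their volumes are bounded below.

By Lemma 6.1 and scaling, the part $\{r<s_j\}$ of $V_j$ can be replaced by a cap $P_j\cong\mathbb{CP}^2\setminus\{pt\}$ of diameter at most $3s_j$. The cap does not depend on $k$. Doing this for all $j\le k$ gives closed smooth 4-manifolds $M_k$ with $\mathrm{Ric}\ge0$. Their diameters are bounded, since $\sum s_j<\infty$.

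Collapse each $P_j$ to $o_j$, and stretch $s_j\le r\le2s_j$ linearly onto $0\le r\le2s_j$. This defines a 2-Lipschitz surjection $\pi_k:M_k\to S_k$. In particular, the $M_k$ do not collapse.

**The limit.** A subsequence of $M_k$ converges to a compact non-collapsed Ricci limit $X^4$, and the maps $\pi_k$ converge to a 2-Lipschitz map $\pi:X\to\mathbb R^5$. By (R2), $\partial X=\emptyset$. Each $P_j$ is an open subset of $X$, and $\pi(P_j)=\{o_j\}$.

Let $\tilde E$ be the set of limits of sequences of points taken from distinct caps. By compactness $\pi(\tilde E)=E$, so
$$\mathcal H^2(\tilde E)\ge\tfrac14\mathcal H^2(E)>0.$$

Each $P_j$ contains a projective line. This 2-sphere is not null-homotopic in $X$, because collapsing $X\setminus P_j$ to a point maps it to a generator of $H_2(\mathbb{CP}^2)$. Every neighbourhood of a point of $\tilde E$ contains some $P_j$. So no such point has a contractible neighbourhood, and none is a manifold point.

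For $N>4$, take the product with a flat torus $T^{N-4}$. The same spheres show that $\tilde E\times T^{N-4}$ consists of non-manifold points. Its Lipschitz image $E\times T^{N-4}$ has positive $\mathcal H^{N-2}$-measure. This proves Theorem B. ∎
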